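\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{natbib}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ex}{Example}

\begin{document}

\title{Infinitely divisible regenerative sets and random cutouts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A regenerative subset of $[0,\infty)$ is infinitely divisible if, for every $n$, it is distributed as the intersection of $n$ i.i.d. regenerative sets. The set left uncovered by independent random intervals, placed on the half-line or on a lattice, has this property. We prove that there are no other examples.

We also characterize the pairs of independent regenerative sets that meet away from the origin. Neither result assumes that a renewal density exists. Both come from restarting the sets at a first common point, which gives an inequality strong enough to force absolute continuity.
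\end{abstract}

\maketitle

\section{Introduction}

Coverings of the line by random intervals are closely tied to renewal theory. \cite{M72} removed from $[0,\infty)$ a Poisson family of open intervals and observed that what remains, the \emph{random cutout}, is a regenerative set, the continuous analogue of a renewal process. \cite{S72} decided when anything remains, and \cite{FFS85} computed the renewal measure. On $\N$ the same mechanism is the firework model of \cite{JMZ11}, in which each individual passes a rumor to those within a random distance on its right. \cite{GGJR14} solved that model by expressing the tail of the first covered stretch as a renewal sequence. For recent progress on the question of when covering occurs, see \cite{AM26} and \cite{Z26}.

Superposing two families of intervals amounts to intersecting the uncovered sets. A cutout is therefore, for every $n$, the intersection of $n$ i.i.d. regenerative sets, and a regenerative set with this property is called \emph{infinitely divisible}. Is every infinitely divisible regenerative set a cutout? \cite{K67,K68} settled the matter for subsets of $\N$ and for sets of positive Lebesgue measure. In these two cases fixed points belong to the set with positive probability, and such probabilities multiply under intersection. The general problem, which includes the ranges of all driftless subordinators, goes back to \cite{H77} and \cite{FFS85}; see also \cite{F96} and \cite{Mol05}. As far as we know, it has remained open.

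The obstacle is that intersections of regenerative sets of measure zero have been understood only under regularity assumptions. \cite{H77} and \cite{B99a} obtained criteria for a nontrivial intersection, and product formulas for its renewal density, for sets with sufficiently regular renewal densities. The potential theory of \cite{E87}, \cite{FS89} and \cite{KX09} needs much less, but its conclusions for a prescribed starting point still rest on absolute continuity. In the divisibility problem the factors are not ours to choose, and renewal measures can be singular. Dropping absolute continuity is not a formality: when one of the two sets is an arithmetic progression, it amounts to the theorem of \cite{Ke69} that a driftless subordinator with infinite L\'evy measure hits no given positive point.

In this paper we prove that every infinitely divisible regenerative set is a cutout, either of the half-line or of a lattice. On the way we obtain, with no regularity assumption, a necessary and sufficient condition for two independent regenerative sets to meet, and the law of the intersection of $n$ i.i.d. ones.

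Our main theorem runs the correspondence of \cite{GGJR14} in the opposite direction. Its proof uses a standard convolution identity between the tail of the gaps and the renewal measure, which for lattice cutouts is equivalent to their key lemma. We write this identity for the $n$th root of a regenerative set and let $n$ diverge. The gaps of the root then turn into the covering intervals. To do so we must first show that the roots have renewal densities, and this is the main new step. Renewal at a first common point gives an inequality between measures, and in Fourier space this inequality says that a certain set of frequencies is an approximate subgroup of $\R$. Such a set is either bounded or relatively dense, and these two cases correspond to absolute continuity and to discreteness.

\section{Models and main results}

Throughout, $\N=\{0,1,\ldots\}$. A \emph{subordinator} is a nondecreasing, possibly killed L\'evy process $X=(X_s)_{s\ge0}$ with values in $[0,\infty]$ and $X_0=0$. Thus $E[e^{-\lambda X_s}]=e^{-s\Phi(\lambda)}$ for $\lambda>0$, where
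\[
\Phi(\lambda)=\beta\lambda+\int_{(0,\infty]}(1-e^{-\lambda x})\,\Pi(dx).
\]
Here $\beta\ge0$ is the drift, and an atom of the L\'evy measure $\Pi$ at $\infty$ represents killing. We exclude $\Phi\equiv0$. A \emph{regenerative set} is a random closed set distributed as the closure $A$ of the set of finite values of a subordinator. Its \emph{renewal measure} is
\[
V(dx)=\int_0^\infty P(X_s\in dx)\,ds,\qquad x\in[0,\infty).
\]
It determines the law of $A$ and is determined by it up to a constant factor, which corresponds to a linear change of time. A density of $V$ is called a \emph{renewal density}.

If $\beta=0$ and $\Pi$ is finite, then $A$ is the set of epochs of a possibly terminating renewal process, and we call it \emph{discrete}. In this case we give $\Pi$ total mass one, so that $V(\{x\})=P(x\in A)$. The \emph{trivial} set, almost surely equal to $\{0\}$, is discrete. In all other cases $A$ is called \emph{perfect}. The intersection of independent regenerative sets is again regenerative; see \cite{H77} and \cite{B99b}.

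\subsection{Cutouts and infinite divisibility}

A regenerative set $A$ is an \emph{$n$th root} of a regenerative set $R$ if the intersection of $n$ independent copies of $A$ has the law of $R$. We say that $R$ is \emph{infinitely divisible} if it has an $n$th root for every $n$.

There are two kinds of cutouts. Let $\mu$ be a measure on $(0,\infty]$ with $\bar\mu(x):=\mu((x,\infty])<\infty$ for all $x>0$. Let $(x_j,l_j)$ be the points of a Poisson process on $[0,\infty)\times(0,\infty]$ with intensity $dx\,\mu(dl)$. The \emph{Poisson cutout} is
\[
C_\mu:=[0,\infty)\setminus\bigcup_j\,(x_j,x_j+l_j).
\]
Next, let $h>0$ and let $(L_j)_{j\ge0}$ be i.i.d. with values in $\N\cup\{\infty\}$ and $\alpha_k:=P(L_0\le k)$. The \emph{lattice cutout} is
\[
C_{h,\alpha}:=\{kh:\ k\in\N\text{ and }j+L_j<k\text{ for all }0\le j<k\}.
\]
For $h=1$, its first positive point is the first individual that the firework rumor fails to reach.

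\begin{theo}\label{theo:main}
For a regenerative set $R$ with renewal measure $U$, the following are equivalent.
\begin{enumerate}[(i)]
\item $R$ is infinitely divisible.
\item $R$ has an $n$th root for infinitely many $n$.
\item Either $R$ is trivial, or $U$ has a positive, nonincreasing, log-convex density on $(0,\infty)$, or $U=\sum_{k\ge0}u_k\delta_{kh}$ for some $h>0$ and a positive, nonincreasing, log-convex sequence $(u_k)$.
\item $R$ is distributed as a Poisson cutout or as a lattice cutout.
\end{enumerate}
\end{theo}

The new implication is (ii)$\Rightarrow$(iii).

\begin{ex}
The stable regenerative set of index $\gamma\in(0,1)$ has $\beta=0$, $\Pi(dx)=x^{-1-\gamma}dx$ and renewal density proportional to $x^{\gamma-1}$. As is well known, it is infinitely divisible. If $\Pi$ is restricted to $(0,1]$, this property is lost. Indeed, the resulting set is perfect, has gaps, and has none longer than $1$, whereas for $\mu\ne0$ the set $C_\mu$ misses $[1,3]$ with positive probability.
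\end{ex}

\subsection{Intersections}

To a renewal measure $V$ we associate the finite measure
\[
\nu(dx):=e^{-x}V(dx).
\]
We write $\check\nu$ for its image under $x\mapsto-x$. When several sets $A_j$ are involved, their subordinators, measures and exponents carry the index $j$.

Two independent discrete sets can meet away from $0$ exactly when their renewal measures share a positive atom. The next result covers all the other cases.

\begin{theo}\label{theo:pair}
Let $A_1$ and $A_2$ be independent nontrivial regenerative sets, at least one of them perfect. Then $P(A_1\cap A_2\ne\{0\})>0$ if and only if $\nu_1*\check\nu_2$ has a bounded density with respect to Lebesgue measure.
\end{theo}

The form of this criterion is due to \cite{B99a}; see also \cite{KX09}. What is new is that absolute continuity is part of the conclusion. For identically distributed sets we can also identify the intersection.

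\begin{theo}\label{theo:iid}
Let $n\ge2$, let $A_1,\ldots,A_n$ be i.i.d. perfect regenerative sets with renewal measure $V$, and let $R=A_1\cap\dots\cap A_n$.
\begin{itemize}
\item If $V$ has a density $v$ with $\int_0^1v^n<\infty$, then $R$ is perfect and has renewal density $v^n$.
\item Otherwise $R=\{0\}$ almost surely.
\end{itemize}
\end{theo}

\begin{ex}
Let $A_1$ be perfect and suppose that $P(x\in A_1)>0$ for some $x>0$. Apply Theorem \ref{theo:pair} with $A_2=x\N$. Since $\nu_2\ge\delta_0$, the measure $\nu_1$ has a bounded density. Its Laplace transform $1/\Phi_1(1+\lambda)$ is then $O(1/\lambda)$, so the drift is positive. This is the theorem of \cite{Ke69} quoted in the Introduction. Our proofs do not use it.
\end{ex}

\begin{ex}
Take $\beta=0$ and $\Pi=\sum_{k\ge1}\delta_{1/k!}$. The Fourier transform of $\nu$ is $1/\Phi(1-\ii\xi)$, which tends to $1/\Phi(1)\neq0$ along $\xi=2\pi m!$. So this perfect set has no renewal density. By Theorem \ref{theo:iid}, two independent copies of it meet only at $0$, and it has no $n$th root for any $n\ge2$.
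\end{ex}

\section{Renewal measures}\label{sec:renewal}

We collect here the standard facts that we need. A general reference is \cite{B99b}.

Put $p_s(dx):=e^{-x}P(X_s\in dx)$ on $[0,\infty)$. These measures form a convolution semigroup, and $p_s$ has mass $e^{-s\Phi(1)}$. We have
\[
p_s*\nu=\int_s^\infty p_a\,da,\qquad \nu^{*k}=\int_0^\infty\frac{a^{k-1}}{(k-1)!}\,p_a\,da,
\]
and therefore
\begin{equation}\label{eq:basic}
p_s*\nu\le\nu,\qquad s\,p_s*\nu\le\nu*\nu,\qquad \nu^{*k}\ll\nu .
\end{equation}
By the last relation, the support of $V$ is closed under addition. It is thus unbounded if $A$ is nontrivial. If $A$ is perfect, then $V(\{0\})=0$ while $V([0,\eps])>0$ for every $\eps>0$, so the support is $[0,\infty)$.

We will use the random measures on $[0,\infty)$
\[
\eta^s:=\int_s^\infty e^{-X_a}\delta_{X_a}\,da,\qquad \eta:=\eta^0 .
\]
They are carried by $A$ and have means $p_s*\nu$ and $\nu$.

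For $t>0$ let $D_t:=\min(A\cap[t,\infty))$, with $\min\emptyset=\infty$. The strong Markov property (the case $n=1$ of Lemma \ref{lemma:restart} below) gives
\begin{equation}\label{eq:first}
V|_{[t,\infty)}=P(D_t\in\cdot\,,\,D_t<\infty)*V .
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
\int_{[t,\infty)}e^{-\lambda x}\,V(dx)=E[e^{-\lambda D_t}]\int_{[0,\infty)} e^{-\lambda x}\,V(dx),\qquad\lambda>0 .
\end{equation}
If $V$ has a density $v$, then \eqref{eq:first} and Minkowski's inequality also give
\begin{equation}\label{eq:local}
\int_t^{t+1}v^n\le\int_0^1v^n,\qquad n\ge1 .
\end{equation}

The Laplace transform of $V$ is $1/\Phi(\lambda)$, and that of
\[
m(dx):=\beta\,\delta_0(dx)+\Pi((x,\infty])\,dx
\]
is $\Phi(\lambda)/\lambda$. Hence
\begin{equation}\label{eq:dual}
m*V=\text{Lebesgue measure on }[0,\infty).
\end{equation}

The Fourier transforms of $p_s$ and $\nu$ are $e^{-s\psi}$ and $1/\psi$, where $\psi(\xi):=\Phi(1-\ii\xi)=\Phi(1)+\rho(\xi)-\ii\theta(\xi)$ and
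\[
\rho(\xi):=\int_{(0,\infty)}(1-\cos\xi x)e^{-x}\,\Pi(dx),\qquad
\theta(\xi):=\beta\xi+\int_{(0,\infty)}\sin(\xi x)e^{-x}\,\Pi(dx).
\]
Both functions are continuous and vanish at $0$; $\rho$ is even and $\theta$ is odd. The identities $1-\cos a=|1-e^{\ii a}|^2/2$ and
\[
\sin a+\sin b-\sin(a+b)=(1-\cos b)\sin a+(1-\cos a)\sin b
\]
yield
\begin{equation}\label{eq:quasi}
\rho(\xi+\xi')\le2\rho(\xi)+2\rho(\xi'),\qquad
|\theta(\xi+\xi')-\theta(\xi)-\theta(\xi')|\le\rho(\xi)+\rho(\xi').
\end{equation}

Finally we recall the laws of the cutouts. The following result is due to \cite{FFS85}; see also \citet[Chapter 7]{B99b}.

\begin{prop}\label{prop:ffs}
Let $u_\mu(x):=\exp\int_x^1\bar\mu(y)\,dy$ for $x>0$. If $\int_0^1u_\mu=\infty$, then $C_\mu$ is trivial. Otherwise $C_\mu$ is a regenerative set with renewal density $u_\mu$.
\end{prop}

An atom of $\mu$ at $\infty$, of mass $\kappa$, is harmless here. It cuts the set at an independent exponential level, which multiplies the renewal density by $e^{-\kappa x}$.

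As for $C_{h,\alpha}$, the event that $kh$ is uncovered depends on $(L_j)_{j<k}$, and on this event the later sites depend only on $(L_j)_{j\ge k}$. So $C_{h,\alpha}$ is a discrete regenerative set, with
\begin{equation}\label{eq:lattice}
u_k:=P(kh\in C_{h,\alpha})=\alpha_0\cdots\alpha_{k-1}.
\end{equation}
If $Th$ is its first positive point, the lattice form of \eqref{eq:dual} is $\sum_{j=0}^ku_j\,P(T>k-j)=1$. It says that $(P(T>k))_{k}$ is the renewal sequence whose inter-arrival tail is $(u_k)_k$, which is Lemma 1 of \cite{GGJR14}.

\section{Proofs}

\subsection{Renewal at a common point}

Let $X^1,\ldots,X^n$ be independent subordinators with regenerative sets $A_1,\ldots,A_n$. Fix $t>0$ and put
\[
D:=\min\big(A_1\cap\dots\cap A_n\cap[t,\infty)\big).
\]
On $\{D<\infty\}$ define $\tau_j:=\inf\{s:X^j_s\ge D\}\in(0,\infty)$ and $\tilde X^j_s:=X^j_{\tau_j+s}-D$. The first lemma is the form of the regeneration property that we need.

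\begin{lemma}\label{lemma:restart}
Suppose that $P(D<\infty)>0$. Conditionally on $\{D<\infty\}$, the family $(\tilde X^1,\ldots,\tilde X^n)$ has the law of $(X^1,\ldots,X^n)$ and is independent of $(D,\tau_1,\ldots,\tau_n)$.
\end{lemma}

\begin{proof}
Fix $j$ and condition on $(X^l)_{l\ne j}$, so that $F:=[t,\infty)\cap\bigcap_{l\ne j}A_l$ is a fixed closed set. The stopping times $\sigma_k:=\inf\{s:\dist(X^j_s,F)<1/k\}$ increase to a stopping time $\sigma$.

If $D<\infty$, then $D$ equals $X^j_s$ or $X^j_{s-}$ for some finite $s$. In both cases $\sigma_k\le s$, $X^j_{\sigma_k}\le D$ and $\dist(X^j_{\sigma_k},F)\le1/k$. By quasi-left-continuity, $X^j_\sigma=\lim_kX^j_{\sigma_k}$ almost surely on $\{\sigma<\infty\}$. So $X^j_\sigma$ is a point of $A_j\cap F$ not exceeding $D$. This gives $X^j_\sigma=D$, and then $\sigma=\tau_j$. In particular, $\{D<\infty\}$ coincides almost surely with $\{\sigma<\infty,\,X^j_\sigma\in F\}$.

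By the strong Markov property at $\sigma$, given $\{D<\infty\}$ the process $\tilde X^j$ has the law of $X^j$ and is independent of $(D,\tau_j,(X^l)_{l\ne j})$. These variables determine $\tau_l$ and $\tilde X^l$ for all $l\ne j$. Since $j$ was arbitrary, the lemma follows.
\end{proof}

Let $\tilde\eta_j$ be built from $\tilde X^j$ as $\eta_j$ is from $X^j$. On $\{D<\infty\}$,
\begin{equation}\label{eq:shift}
\eta_j|_{[D,\infty)}=\eta_j^{\tau_j}=e^{-D}\,\delta_D*\tilde\eta_j .
\end{equation}

\begin{lemma}\label{lemma:key}
Suppose that $P(A_1\cap\dots\cap A_n\ne\{0\})>0$. There exist $s,c>0$ such that
\[
\int f\,d\bigotimes_{j=1}^n(p^j_s*\nu_j)\ \ge\ c\int f\,d\bigotimes_{j=1}^n\nu_j
\]
for every Borel $f:\R^n\to[0,\infty]$ that is invariant under the translations by $(x,\ldots,x)$, $x\in\R$.
\end{lemma}

\begin{proof}
Choose $t$ with $P(D<\infty)>0$, and then $s>0$ such that $\Omega_s:=\{D<\infty,\ \min_j\tau_j\ge s\}$ has positive probability. On $\Omega_s$ we have $\eta_j^s\ge\eta_j^{\tau_j}$ for every $j$. By \eqref{eq:shift} and the invariance of $f$,
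\[
\int f\,d\bigotimes_j\eta_j^s\ \ge\ {\bf 1}_{\Omega_s}\,e^{-nD}\int f\,d\bigotimes_j\tilde\eta_j .
\]
Taking expectations and using Lemma \ref{lemma:restart}, we get the claim with $c=E[e^{-nD}{\bf 1}_{\Omega_s}]$.
\end{proof}

\subsection{Two independent sets}

We write $|B|$ for the Lebesgue measure of $B\subset\R$, and $kB$ for the sumset $B+\dots+B$ with $k$ terms. The next lemma combines the covering argument of \cite{R99} with the fact that an unbounded approximate subgroup of $\R$ is relatively dense. The latter is in the spirit of Weil's lemma on one-parameter subgroups; see \cite{Sch73} and \cite{Fi19}.

\begin{lemma}\label{lemma:group}
Let $B\subset\R$ be a closed symmetric neighborhood of $0$. Suppose that, for some $K<\infty$,
\[
|5B\cap[-2N,2N]|\le K\,|B\cap[-N,N]|\qquad\text{for all }N>0 .
\]
Then either $B$ is bounded, or $2B+[-L,L]=\R$ for some $L<\infty$.
\end{lemma}

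\begin{proof}
Let $F\subset4B$ be a finite set such that the translates $z+B$, $z\in F$, are pairwise disjoint. For $N\ge\max_F|z|$, the sets $z+(B\cap[-N,N])$ lie in $5B\cap[-2N,2N]$. Hence $F$ has at most $K$ elements. Choose such an $F$ of maximal cardinality. For every $\xi\in4B$ the set $\xi+B$ then meets some $z+B$, so $4B\subset F+2B$.

If $B$ is unbounded, pick $b\in B$ with $b\ge1+\max_F|z|$. For $\xi\in2B$ we have $\xi+b\in4B$, so $\xi+b-z\in2B$ for some $z\in F$. Starting from $0$, we obtain a sequence in $2B$ with increments in $[1,2b]$. By symmetry, the second alternative holds with $L=2b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:pair}]
Let $g:=\nu_1*\check\nu_2$.

\emph{Necessity.} Suppose that $P(A_1\cap A_2\ne\{0\})>0$. Applying Lemma \ref{lemma:key} to functions of $x_1-x_2$, and then \eqref{eq:basic}, we obtain the inequalities between measures
\begin{equation}\label{eq:gg}
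c\,g\ \le\ p^1_s*\check p^2_s*g\ \le\ s^{-2}\,g*g .
\end{equation}
It suffices to prove that $H:=|\hat g|^2=|\psi_1\psi_2|^{-2}$ is integrable. Indeed, $g$ then has a density in $L^2$, so $g*g$ has a bounded density, and by \eqref{eq:gg} so does $g$.

Write $\rho:=\rho_1+\rho_2$ and
\[
B_r:=\{\xi:\ \max(\rho(\xi),|\theta_1(\xi)|,|\theta_2(\xi)|)\le r\},\qquad r>0 .
\]
Each $B_r$ is a closed symmetric neighborhood of $0$ on which $H$ is bounded away from zero. By \eqref{eq:quasi},
\begin{equation}\label{eq:sum}
B_r+B_r\subset B_{4r}.
\end{equation}

Let $N>0$. Convolve the first inequality in \eqref{eq:gg} with the centered Gaussian density of variance $N^{-2}$ and take $L^2$ norms. Plancherel's theorem gives
\[
c^2\int H(\xi)e^{-\xi^2/N^2}d\xi\le\int e^{-2s\rho(\xi)}H(\xi)e^{-\xi^2/N^2}d\xi .
\]
Both integrals are finite because $H$ is bounded. Fix $r\ge1$ with $e^{-2sr}\le c^2/2$. The contribution of $\{\rho>r\}$ can be absorbed in the left-hand side, so
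\begin{equation}\label{eq:absorb}
\frac{c^2}{2}\int H(\xi)e^{-\xi^2/N^2}d\xi\le\int_{\{\rho\le r\}}H(\xi)e^{-\xi^2/N^2}d\xi .
\end{equation}
Put $B:=B_{4r}$. Partition $\{\rho\le r\}$ according to the integer parts $(k_1,k_2,k_3)$ of $\theta_1(\xi)$, $\theta_2(\xi)$ and $\xi/N$. By \eqref{eq:quasi}, the difference of two points in the same piece lies in $B\cap[-N,N]$. So each piece has measure at most $|B\cap[-N,N]|$. Since $|\psi_j|^2\ge\Phi_j(1)^2+\theta_j^2$, the integrand is at most $C\prod_{l=1}^3(1+k_l^2)^{-1}$ on that piece, where $C$ depends neither on $N$ nor on the piece. Summing over the pieces in \eqref{eq:absorb}, we find $C'<\infty$ such that
\begin{equation}\label{eq:doubling}
\int_{-2N}^{2N}H(\xi)\,d\xi\le C'\,|B\cap[-N,N]|\qquad\text{for all }N>0 .
\end{equation}

By \eqref{eq:sum}, $H$ is bounded away from zero on $5B$. Hence \eqref{eq:doubling} implies the hypothesis of Lemma \ref{lemma:group}. Suppose that $2B+[-L,L]=\R$. By continuity and \eqref{eq:sum}, $B_{r'}=\R$ for some $r'$. Fatou's lemma then gives, for $j=1,2$,
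\[
\int_{(0,\infty)}e^{-x}\,\Pi_j(dx)\le\liminf_{T\to\infty}\frac1T\int_0^T\rho_j(\xi)\,d\xi\le r' .
\]
So $\Pi_j$ is finite, and then $\beta_j=0$ because $\theta_j$ is bounded. Both sets would be discrete, contrary to our assumption. Therefore $B$ is bounded, and letting $N\to\infty$ in \eqref{eq:doubling} shows that $H$ is integrable.

\emph{Sufficiency.} This is a second moment argument. We may assume that $A_1$ is perfect. Suppose that $g$ has a density, also denoted by $g$, bounded by $G$. The function $g*g$ is then continuous and not identically zero. The support of $g$ is $\R$, since that of $\nu_1$ is $[0,\infty)$ and that of $\nu_2$ is unbounded. It follows that $g*g*g>0$ everywhere. By \eqref{eq:basic} we have $g^{*3}\ll g$, so $g>0$ almost everywhere, and
\begin{equation}\label{eq:positive}
(g*g)(0)=\int g(x)g(-x)\,dx>0 .
\end{equation}

Let $I_\eps:=[-\eps,\eps]$ and, for $a\ge0$,
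\[
Z_\eps(a):=\eps^{-1}\,(\eta_1^a\otimes\eta_2)\{(x,y):x-y\in I_\eps\}.
\]
Its mean is $\eps^{-1}(p^1_a*g)(I_\eps)\le2Ge^{-a\Phi_1(1)}$. The square of $Z_\eps(0)$ is an integral over two times for $X^1$ and two times for $X^2$, which can be ordered in four ways. Let $x$ and $x+x'$ be the successive positions of $X^1$, and $y$ and $y+y'$ those of $X^2$, with $x',y'\ge0$. Whichever way the positions are matched, the two constraints imply $|x-y|\le\eps$ and $|x'-y'|\le2\eps$. The exponential weight is at most $e^{-x-x'-y-y'}$. By the Markov property,
\[
E[Z_\eps(0)^2]\le4\eps^{-2}g(I_\eps)\,g(I_{2\eps})\le32\,G^2 .
\]

Assume now that $A_1\cap A_2=\{0\}$ almost surely, and let $0<a<a'$. The finite values of $X^1$ on $[a,a']$ lie in a compact subset of $A_1\setminus\{0\}$, which is at a positive distance from $A_2$. So, almost surely, $Z_\eps(a)-Z_\eps(a')=0$ for small $\eps$. By the $L^2$ bound, the mean of this difference tends to $0$. Letting $a'\to\infty$, we get $\eps^{-1}(p^1_a*g)(I_\eps)\to0$ for every $a>0$. Finally,
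\[
\eps^{-1}(g*g)(I_\eps)=\int_0^\infty\!\!\int_0^\infty\eps^{-1}(p^1_a*\check p^2_b*g)(I_\eps)\,da\,db .
\]
The integrand is at most $\eps^{-1}(p^1_a*g)(I_\eps)$ by \eqref{eq:basic}, and also at most $2Ge^{-a\Phi_1(1)-b\Phi_2(1)}$. Dominated convergence gives $(g*g)(0)=0$, which contradicts \eqref{eq:positive}.
\end{proof}

\subsection{Identically distributed sets}

\begin{proof}[Proof of Theorem \ref{theo:iid}]
Suppose first that $P(R\ne\{0\})>0$. By Theorem \ref{theo:pair}, $\nu*\check\nu$ has a density bounded by some $G$. For every Gaussian probability density $k$ we then have
\[
\|\nu*k\|_2^2=\int(k*\check k)\,d(\nu*\check\nu)\le G .
\]
Letting the variance tend to $0$, we see that $\hat\nu\in L^2$. So $\nu$ has a density $w$.

Now let $k_\eps:=\eps^{-1}{\bf 1}_{[-\eps,0]}$ and $w_\eps:=w*k_\eps\in L^1\cap L^\infty$. Apply Lemma \ref{lemma:key} to $f(x_1,\ldots,x_n)=\int\prod_jk_\eps(x-x_j)\,dx$, and then use \eqref{eq:basic}. This gives a constant $C$, independent of $\eps$, such that
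\[
\|w_\eps\|_n\le C\,\|w*w_\eps\|_n .
\]
Write $w=w'+w''$ with $w'\in L^1\cap L^\infty$ and $\|w''\|_1\le1/(2C)$. By Young's inequality,
\[
\|w_\eps\|_n\le C\|w'\|_n\|w\|_1+\tfrac12\|w_\eps\|_n .
\]
Hence $\|w_\eps\|_n$ is bounded in $\eps$, and $w\in L^n$ by Fatou's lemma. So $v(x):=e^xw(x)$ is a density of $V$ with $\int_0^1v^n<\infty$. This proves the second item.

Conversely, suppose that $V$ has such a density. By \eqref{eq:local}, $w(x):=e^{-x}v(x)$ belongs to $L^n$. Then $W(x,y):=w(x\wedge y)\,w(|x-y|)$ belongs to $L^n([0,\infty)^2)$. By the Markov property, the mean of $\eta_j\otimes\eta_j$ is at most $W(x,y)\,dx\,dy$. Define $w_\eps$ as above, and let $W_\eps(x,y)$ be the average of $W$ over $[x,x+\eps]\times[y,y+\eps]$. Then $w_\eps\to w$ and $W_\eps\to W$ in $L^n$. The random function
\[
M_\eps(x):=\prod_{j=1}^n\eps^{-1}\eta_j([x,x+\eps]),\qquad x\ge0,
\]
satisfies
\[
E[M_\eps(x)]=w_\eps(x)^n,\qquad E[M_\eps(x)M_\eps(y)]\le W_\eps(x,y)^n .
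\]
In particular, the variables $\int_0^\infty M_\eps$ are bounded in $L^2(P)$.

Fix $t>0$ and let $D=\min(R\cap[t,\infty))$. By \eqref{eq:shift} and Lemma \ref{lemma:restart},
\begin{equation}\label{eq:after}
E\int_D^\infty M_\eps=E[e^{-nD}]\int_0^\infty w_\eps^n .
\end{equation}
We claim that $E\int_t^DM_\eps\to0$. For $\delta>0$ and $T>t$, cover $[t,D)$ by the three sets
\[
J:=[t,(D-\delta)\wedge T],\qquad[D-\delta,D),\qquad(T,\infty),
\]
the second one being empty if $D=\infty$. The set $J$ is compact and disjoint from $R$, so $\max_j\dist(\cdot,A_j)$ is bounded away from zero on it. Thus $M_\eps$ vanishes on $J$ for small $\eps$, and $E\int_JM_\eps\to0$ by the $L^2$ bound. The square of the integral over the second set is at most $\iint_{|x-y|\le\delta}M_\eps(x)M_\eps(y)\,dx\,dy$. Therefore
\[
\limsup_{\eps\to0}E\int_t^DM_\eps\le\Big(\iint_{|x-y|\le\delta}W^n\Big)^{1/2}+\int_T^\infty w^n .
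\]
Letting $\delta\to0$ and $T\to\infty$ proves the claim.

Together with \eqref{eq:after}, the claim gives
\[
\int_t^\infty w^n=E[e^{-nD}]\int_0^\infty w^n\qquad\text{for all }t>0 .
\]
Let $U$ be the renewal measure of $R$, and apply \eqref{eq:tail} to $R$ with $\lambda=n$. We see that $e^{-nx}U(dx)$ and $w(x)^ndx$, once normalized to be probability measures, have the same tails. So $U$ is proportional to $v(x)^ndx$. It has no atom at $0$, so $R$ is perfect.
\end{proof}

\subsection{Infinitely divisible sets}

We treat the perfect and the discrete case in separate lemmas. In both, $n\ge2$ runs through the integers for which a root exists.

\begin{lemma}\label{lemma:perfect}
If $R$ is perfect and has an $n$th root for infinitely many $n$, then it has a positive, nonincreasing, log-convex renewal density on $(0,\infty)$.
\end{lemma}

\begin{proof}
An intersection of discrete sets is discrete, so the roots are perfect. By Theorem \ref{theo:iid}, the renewal measure $U$ of $R$ has a density $u$. Moreover, after a linear change of time, the $n$th root has renewal density $v_n=u^{1/n}$.

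We first check that $u$ is essentially bounded away from zero on compact subsets of $(0,\infty)$. Let $X$ be the subordinator with renewal measure $U$, and let $U':=\int_0^\infty e^{-s}P(X_s\in\cdot)\,ds$ on $[0,\infty)$. This is a finite measure with the same null sets as $U$, so it has a density $u'$ and support $[0,\infty)$. Since $s^2e^{-s}/2\le1$, we have $U\ge U'*U'*U'$. The function $\varphi:=(u'\wedge1)*(u'\wedge1)$ is bounded and continuous, and it takes positive values arbitrarily close to $0$. Hence $\varphi*U'$ is continuous and strictly positive on $(0,\infty)$. As $u\ge\varphi*U'$ almost everywhere, the assertion follows.

The functions $f_n:=n(v_n-1)$ are at most $u$ and decrease to $\log u$. By \eqref{eq:local}, applied to the root with exponent one,
\[
\int_0^1f_n\ge\int_1^2f_n\ge\int_1^2\log u>-\infty .
\]
By monotone convergence, for every $T<\infty$ the function $\log u$ is integrable on $[0,T]$ and $f_n\to\log u$ in $L^1([0,T])$. We extend these functions by zero to the negative half-line.

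Let $m_n(dx)=\beta_n\delta_0(dx)+\Pi_n((x,\infty])\,dx$ be the measure associated with the root in \eqref{eq:dual}. Then $m_n*v_n=1$ almost everywhere on $(0,\infty)$, which we rewrite as
\begin{equation}\label{eq:convex}
(m_n*f_n)(x)=n\Big(1-\beta_n-\int_0^x\Pi_n((y,\infty])\,dy\Big)\qquad\text{for a.e. }x>0 .
\end{equation}
The right-hand side is a convex nonincreasing function of $x$.

Since $v_n\to1$ almost everywhere and $v_n\le1+u$, the Laplace transform of $m_n$ satisfies
\[
\int e^{-\lambda x}\,m_n(dx)=\Big(\lambda\int_0^\infty e^{-\lambda x}v_n(x)\,dx\Big)^{-1}\longrightarrow1,\qquad\lambda>0 .
\]
By the continuity theorem, $m_n([0,x])\to1$ for every $x>0$. Translations are continuous in $L^1$, so $m_n*\log u\to\log u$ in $L^1([0,T])$. Also
\[
\|m_n*(f_n-\log u)\|_{L^1([0,T])}\le m_n([0,T])\,\|f_n-\log u\|_{L^1([0,T])}\longrightarrow0 .
\]
Along a subsequence, the convex nonincreasing functions in \eqref{eq:convex} therefore converge almost everywhere to the finite function $\log u$. So $\log u$ has a convex nonincreasing version on $(0,\infty)$.
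\end{proof}

For subsets of $\N$, the next lemma is the result of \cite{K67}. Here we must also exclude perfect roots and non-lattice supports.

\begin{lemma}\label{lemma:discrete}
If $R$ is discrete and nontrivial, and has an $n$th root for infinitely many $n$, then $U=\sum_{k\ge0}u_k\delta_{kh}$ for some $h>0$ and a positive, nonincreasing, log-convex sequence $(u_k)$.
\end{lemma}

\begin{proof}
By Theorem \ref{theo:iid}, a perfect root would make $R$ perfect or trivial. So the roots are discrete. Let $u(x):=P(x\in R)$ and $S:=\{x:u(x)>0\}$, a countable set. An $n$th root $A$ satisfies $P(x\in A)=v_n(x):=u(x)^{1/n}$. Since $A$ is countable, almost surely no point of $A\setminus S$ belongs to an independent copy of $A$. Hence $R\subset S$ almost surely, $S\ne\{0\}$, and $U=\sum_{x\in S}u(x)\delta_x$.

The set $S$ is closed under addition, because $u(x+y)\ge u(x)u(y)$. If $x<y$ belong to $S$, then for large $n$
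\[
v_n(x)v_n(y-x)=P(x\in A,\ y\in A)\ge v_n(x)+v_n(y)-1>0,
\]
so $y-x\in S$.

Let $a,b\in S$ with $a>0$. Inclusion-exclusion and the renewal property give
\begin{align*}
0&\le P(a\notin A,\ a+b\notin A,\ 2a+b\in A)\\
&=v_n(2a+b)-2v_n(a)v_n(a+b)+v_n(a)^2v_n(b)\\
&=\frac1n\big(\log u(2a+b)-2\log u(a+b)+\log u(b)\big)+O(n^{-2}).
\end{align*}
Letting $n\to\infty$, and replacing $b$ by $b+ka$, we see that $k\mapsto\log u(b+ka)$ is convex on $\N$. Being bounded above, it is nonincreasing. Since $S$ contains the positive differences of its elements, $u$ is nonincreasing on $S$.

For $x\in S$, the set $S\cap[0,x]$ thus has at most $U([0,x])/u(x)<\infty$ elements. So $S$ has a smallest positive element $h$, and closure under sums and differences gives $S=h\N$. The sequence $u_k:=u(kh)$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The implication (i)$\Rightarrow$(ii) is obvious, and (ii)$\Rightarrow$(iii) is the content of Lemmas \ref{lemma:perfect} and \ref{lemma:discrete}.

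Assume (iii). The trivial set is a lattice cutout with $\alpha_0=0$. If $U$ has a density $u$ as in (iii), then the right derivative of $-\log u$ is finite, nonnegative, nonincreasing and right-continuous. So it equals $\bar\mu$ for some measure $\mu$ on $(0,\infty]$. Then $u=u(1)u_\mu$, and $R$ has the law of $C_\mu$ by Proposition \ref{prop:ffs}. In the lattice case $u_0=1$, and $\alpha_k:=u_{k+1}/u_k$ is nondecreasing and at most $1$. By \eqref{eq:lattice}, $R$ has the law of $C_{h,\alpha}$. This proves (iv).

Finally, assume (iv). By superposition of Poisson processes, $C_{\mu/n}$ is an $n$th root of $C_\mu$. The maximum of $n$ independent radii with distribution function $(\alpha_k^{1/n})_k$ has distribution function $(\alpha_k)_k$, so $C_{h,\alpha^{1/n}}$ is an $n$th root of $C_{h,\alpha}$. This proves (i).
\end{proof}

\section{Discussion and possible extensions}

We end with two remarks and three questions that we have not settled.
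\begin{enumerate}
\item The proof recovers the covering intervals from the roots. Convergence of the convex functions in \eqref{eq:convex} implies convergence of their derivatives, so $n\,\Pi_n((x,\infty])\to\bar\mu(x)$ at every continuity point of $\bar\mu$.
\item By Theorem \ref{theo:iid}, a perfect set has an $n$th root for a given $n\ge2$ if and only if it has a renewal density $u$ and $u^{1/n}$ is again a renewal density. The root is then unique in law. Uniqueness can fail for discrete sets, since the diffuse part of the inter-arrival law of a root leaves no trace in the intersection.
\item Theorem \ref{theo:pair} decides whether two sets with different laws meet, but it does not give the law of their intersection. One would like a formula that remains valid for singular renewal measures.
\item We have considered identically distributed factors. It is natural to ask whether a regenerative set must be a cutout if it can be written as an intersection of independent regenerative sets, all arbitrarily close in law to $[0,\infty)$.
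\item Our roots are regenerative by definition, and Lemma \ref{lemma:restart} depends on this. We do not know which regenerative sets are, for every $n$, intersections of $n$ i.i.d. random closed sets of an arbitrary kind.
\end{enumerate}

\end{document}
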